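\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib,algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\T}{{\mathrm T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\allowdisplaybreaks

\title{\bf Valid and minimax covariate adjustment with an arbitrary learner under stratified randomization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Machine learning is increasingly used to adjust for baseline covariates in randomized trials. The usual justification of cross-fitted confidence intervals requires the fitted functions to converge or to be stable, which is hard to verify with high-dimensional data. In this paper, we remove this requirement. Under stratified randomization and second-moment conditions on the outcomes, we construct a Wald interval for the average treatment effect that has asymptotically exact coverage for every learning algorithm. We also determine how short such an interval can be. Suppose that the excess risk of the learner is at most $\rho(t)$ when it is trained on a fraction $t$ of the sample. Without knowing $\rho$, our interval has the length that corresponds to the variance $V+\Lambda(\rho)$. Here $V$ is the semiparametric efficiency bound, and $1/\Lambda(\rho)$ is the infimum of $\int_0^1\varphi$ over polynomials $\varphi\ge1/\rho$ with nonnegative coefficients. A matching lower bound shows that no procedure can guarantee less. In particular, the excess risk at half of the sample size can always be attained, whereas the excess risk at the full sample size cannot be attained in general, even up to a constant factor.
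\end{abstract}

\section{Introduction}

Stratified randomization balances a few prognostic factors between the arms of a trial. The remaining baseline covariates can be used in the analysis to gain precision, and machine learning is attractive when they are numerous or act nonlinearly. The resulting confidence interval should be valid however well or badly the learning algorithm behaves.

\citet{Tu2023} studied this problem under general stratified designs. Their Theorem 4 shows that cross-fitting \citep{Chernozhukov2018} gives valid Wald inference provided that the fitted functions converge in $L_2$ (their Assumption 6). The variance equals the efficiency bound if the limits are the true regression functions. \citet{Rafi2023} and \citet{Bannick2023} obtained closely related results, and convergence of the fit is also assumed by \citet{Lu2025} and \citet{Fava2025}. Without such a condition, the folds are dependent to first order and cross-fitted statistics can have non-normal limits \citep{Kim2024,He2026}.

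Several remedies are available. \citet{Fava2026} corrects for the correlation between folds, under stability and locality conditions on the learner. A single split avoids the dependence but gives up the training units. Sequential schemes evaluate each unit with a fit based on earlier units \citep{Luedtke2016}. The version of \citet{Li2026} allows nonconverging fits, provided that the conditional variance of the estimator stabilizes. The loss from these last two approaches matters when the learner needs a substantial fraction of the sample, as it often does in high dimensions. We know of no earlier result that identifies the smallest possible loss.

In this paper, we first construct an interval with asymptotically exact coverage under no assumption on the learner (Theorem~\ref{thm:main}). It is efficient when the learner is consistent and is asymptotically no longer than the unadjusted interval. For a general learner, we bound its length by an explicit functional of the learning curve. We then show that this bound is optimal, including the constant, for every positive learning curve, every allocation ratio and every design considered (Theorem~\ref{thm:lower}). One would most like the variance to be that of an oracle who trains the learner on an independent sample of the full size. Theorem~\ref{thm:lower} shows that this is impossible in general.

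\section{Framework and notation}

We use the framework of \citet{Bugni2018} and \citet{Tu2023}. Unit $i$ has potential outcomes $Y_i(1)$ and $Y_i(0)$, covariates $X_i$, and a stratum label $B_i\in\{1,\dots,K\}$, which we regard as a component of $X_i$. It receives treatment $A_i\in\{0,1\}$, and we observe $Y_i=Y_i(A_i)$. The number of strata $K$ and the target allocation $\pi\in(0,1)$ are fixed. Let $p_{[k]}=P(B_i=k)$, and let $\pi_{n[k]}$ be the treated proportion in stratum $k$. The estimand is $\tau=E\{Y(1)-Y(0)\}$. With $m_a(X)=E\{Y(a)\mid X\}$, the efficiency bound is \citep{Hahn1998,Rafi2023}
\[
V=\frac{E\Var\{Y(1)\mid X\}}{\pi}+\frac{E\Var\{Y(0)\mid X\}}{1-\pi}+\Var\{m_1(X)-m_0(X)\}.
\]
To cover high-dimensional problems, we let the population distribution range over a family $\mathcal P_n$. The covariate space is arbitrary and may change with $n$.

\begin{assumption}\label{a1}
The vectors $(Y_i(1),Y_i(0),X_i)$, $i\le n$, are i.i.d.\ from some $P\in\mathcal P_n$. Over $\bigcup_n\mathcal P_n$, the variables $Y^2(a)$ are uniformly integrable, and $p_{[k]}$ and $V$ are bounded away from zero.
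\end{assumption}
\begin{assumption}\label{a2}
Given $(B_1,\dots,B_n)$, the assignments $(A_1,\dots,A_n)$ are independent of the potential outcomes and covariates, and their law does not otherwise depend on $P$.
\end{assumption}
\begin{assumption}\label{a3}
For each $k$, $\pi_{n[k]}\to\pi$ in probability, uniformly over $\mathcal P_n$.
\end{assumption}

For a single fixed population, Assumption~\ref{a1} asks only for finite second moments, nonempty strata and $V>0$. The other two assumptions are the usual ones, and they cover stratified blocks, biased coins and minimization.

{\bf Notation}. Let $[M]=\{1,\dots,M\}$. For a function $f$ of the covariates, let $\|f\|^2=E\{f^2(X)\}/\{\pi(1-\pi)\}$. The Euclidean norm of a vector or array is $|\cdot|$, and the maximum norm is $|\cdot|_\infty$. We write $\Phi$ for the standard normal distribution function and put $z=\Phi^{-1}(1-\alpha/2)$. Clipping means projecting onto $[-L,L]$, where $L=n^{1/8}$, and $Y^\circ$ is the clipped outcome. Simple randomization means that $A$ is Bernoulli$(\pi)$ and independent of everything else.

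\section{Adjustment with an arbitrary learner}

\subsection{Oracle estimator}

For a fixed function $h$, put
\[
\psi_h=\omega(A)\{Y-h(X)\},\qquad \omega(A)=\frac{A-\pi}{\pi(1-\pi)},\qquad h^*=(1-\pi)m_1+\pi m_0 .
\]
Under simple randomization $E\psi_h=\tau$. Moreover, $E\{\omega^2(A)(Y-h^*(X))\mid X\}=(m_1-h^*)/\pi+(m_0-h^*)/(1-\pi)=0$. Hence, for every square-integrable $f$,
\begin{equation}\label{eq:orth}
E\{\psi_{h^*}\,\omega(A)f(X)\}=0,\qquad \Var(\psi_h)=V+\|h-h^*\|^2 .
\end{equation}
The stratified oracle estimator of \citet{Tu2023} also removes stratum means. Its asymptotic variance, $\varsigma_r^2(\pi)+\varsigma_{Hr}^2$ in their notation, equals $V+D(h)$, where
\[
D(h)=\min_{c\in\mathbb R^K}\|h+c_B-h^*\|^2 .
\]
We call $D(h)$ the excess risk of $h$. The unadjusted stratified estimator has variance $V+D(0)$.

\subsection{Learning curves}

A \emph{learner} is any measurable algorithm that maps a sample of triples $(X,A,Y)$ to a function of the covariates. It may be randomized and may depend on $n$. For example, it may fit $\hat m_1$ and $\hat m_0$ by any method and return $(1-\pi)\hat m_1+\pi\hat m_0$. Let $\hat h_m$ be its clipped output on $m$ i.i.d.\ units under simple randomization.

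\begin{definition}\label{def:curve}
A nonincreasing function $\rho:[0,1]\to[0,\infty)$ is a \emph{learning curve} for a sequence of populations and learners if, for every $t\in(0,1)$,
\[
\limsup_{n\to\infty}\ \max_{tn\le m\le n}E\min\{D(\hat h_m),D(0)\}\le\rho(t).
\]
\end{definition}

A learning curve is only an upper bound, and one always exists because $D(0)$ is bounded. Clipping increases $\|h-h^*\|$ by at most the distance between $h^*$ and its clipped version, which tends to zero. It is therefore sufficient that the unclipped output $h$ satisfies $E\|h-h^*\|^2\le\rho(m/n)+o(1)$ uniformly in $m\le n$.

Call finitely many points $t_s\in[0,1)$ with masses $\nu_s>0$ \emph{admissible} if $\sum_s\nu_st_s^d\le1/(d+1)$ for all integers $d\ge0$. With the convention $1/0=\infty$, define
\begin{equation}\label{eq:Lambda}
\Lambda(\rho)=\inf\Big\{\Big(\sum_s\frac{\nu_s}{\rho(t_s)}\Big)^{-1}:\ (t_s,\nu_s)_s\text{ admissible}\Big\}.
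\end{equation}

\begin{proposition}\label{prop:Lambda}
We have $\rho(1)\le\Lambda(\rho)\le\rho(1/2)$, and $\Lambda(\rho)=0$ if $\rho(t)=0$ for some $t<1$. If $\rho(1)>0$, then the following also hold.
\begin{enumerate}
\item[(i)] $1/\Lambda(\rho)$ is the infimum of $\int_0^1\varphi$ over polynomials $\varphi$ with nonnegative coefficients such that $\varphi\ge1/\rho$ on $[0,1]$.
\item[(ii)] $\Lambda(\rho)\le(\int_0^11/\rho)^{-1}$, with equality if $1/\rho$ is a power series with nonnegative coefficients.
\item[(iii)] $\Lambda(\rho)>\rho(1)$ if $\rho(t)>\rho(1)$ for some $t>1/2$.
\end{enumerate}
\end{proposition}

\subsection{Sample splitting}

Algorithm~\ref{alg} uses an integer $r\ge3$ and a number of folds $M=M_n\to\infty$ with $M\le\log_2n$, so the learner is called at most $n$ times. Put
\[
q=\Big\lfloor\frac{(1-1/r)\,n}{M+1}\Big\rfloor,\qquad N=Mq .
\]
For $l=1,\dots,r-2$, let $E_l$ denote the average over the following random set $S\subseteq[M]$: draw $t$ uniformly from $[l/r,(l+1)/r]$, and then include each fold independently with probability $t$. This average is a finite sum with known weights.

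\begin{algorithm}[t]
\caption{Inference for the average treatment effect with an arbitrary learner.}\label{alg}
\begin{algorithmic}[1]
\State For $i=1,\dots,(M+1)q$, draw an independent $A_i^*\sim\text{Bernoulli}(\pi)$, and pick the first unused unit with stratum $B_i$ and treatment $A_i^*$. If there is none, return $\hat\tau=\hat\sigma=0$. Cut the picked units, in order, into folds $0,1,\dots,M$ of size $q$. Let $\bar\psi_i(h)$ be the mean of $\psi_h$ over fold $i$.
\State For each nonempty $S\subseteq[M]$, let $\hat h_S$ be the clipped output of the learner on the folds in $S$. Put $\hat h_\emptyset=0$.
\State For each $S$, let $\hat g_S$ minimize the mean of $\omega^2(A)\{Y^\circ-g(X)\}^2$ over fold $0$, among $g$ in
\[
\mathcal C_S=\operatorname{conv}\{\hat h_{S'}:S'\subseteq S\}+\{c_B:c\in[-2L,2L]^K\}.
\]
\State For $l=1,\dots,r-2$ and $i\ne j$ in $[M]$, compute
\[
\hat\tau_l=\frac1M\sum_{i=1}^M\bar\psi_i(E_l\hat g_{S\setminus i}),\quad d_{iil}=\bar\psi_i(E_l\hat g_{S\setminus i})-\hat\tau_l,\quad d_{ijl}=\bar\psi_i(E_l\hat g_{S\setminus i})-\bar\psi_i(E_l\hat g_{S\setminus\{i,j\}}).
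\]
Let $\hat\Gamma_{ll'}=(q/M)\sum_{i,j=1}^Md_{ijl}\,d_{jil'}$. Obtain $\hat\Gamma_+$ by setting the negative eigenvalues of $\hat\Gamma$ to zero.
\State Let $\hat b$ minimize $b^\T\hat\Gamma_+b+|b|^2/r$ over probability vectors $b$. Return
\[
\hat\tau=\sum_l\hat b_l\hat\tau_l,\qquad \hat\sigma^2=\frac nN\,\hat b^\T\hat\Gamma_+\hat b,\qquad\text{and the interval }\ \hat\tau\pm z\hat\sigma/\sqrt n .
\]
\end{algorithmic}
\end{algorithm}

Step 1 extracts a simply randomized experiment from the stratified one. Step 3 is stacking \citep{Breiman1996}, with the criterion of \citet{Rubin2008}, applied to the fits on all subsets of $S$. It makes the risk of the stacked fit essentially monotone in $S$. Step 4 averages over training sets and estimates the covariance between folds by deleting one fold at a time. Step 5 chooses the training fractions.

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{a1}--\ref{a3}, there is a sequence $r_n\to\infty$ such that Algorithm~\ref{alg} with $r=r_n$ has the following properties, for every sequence $P_n\in\mathcal P_n$ and every sequence of learners.
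\begin{enumerate}
\item[(i)] $\sqrt n(\hat\tau-\tau)/\hat\sigma\stackrel d\to\mathcal N(0,1)$. This also holds for every fixed $r\ge3$.
\item[(ii)] $\hat\sigma^2\ge V-o_P(1)$, and for every learning curve $\rho$,
\[
\limsup_{n\to\infty}E\hat\sigma\le\Big\{\limsup_{n\to\infty}V+\Lambda(\rho)\Big\}^{1/2}.
\]
\end{enumerate}
\end{theorem}

Because the sequences are arbitrary, the coverage is asymptotically exact uniformly over populations and learners. The algorithm does not use $\rho$. The variance estimator $\hat\sigma^2$ need not converge to a constant, and in general the estimator is only mixed normal before studentization.

\begin{corollary}\label{cor}
In the setting of Theorem~\ref{thm:main}, the following hold.
\begin{enumerate}
\item[(i)] For a fixed $P$ and any learner, $\limsup E\hat\sigma\le\{V+D(0)\}^{1/2}$.
\item[(ii)] For a fixed $P$ and a fixed learner whose output converges in $L_2$, in probability, to some $h$ as the training size grows, $\limsup E\hat\sigma\le\{V+D(h)\}^{1/2}$.
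\item[(iii)] Suppose that, for some $t_0<1$, $\|\hat h_{m_n}-h^*\|=o_P(1)$ whenever $t_0n\le m_n\le n$. Then $\hat\sigma^2-V=o_P(1)$ and $\sqrt{n/V}(\hat\tau-\tau)\stackrel d\to\mathcal N(0,1)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By bounded convergence we may take $\rho\equiv D(0)$, $\rho\equiv D(h)$, and $\rho(t)=C\,1\{t<t_0\}$ with $C$ large, respectively. In (iii), pass to subsequences along which $V$ converges. The two bounds in Theorem~\ref{thm:main}(ii) then force $\hat\sigma-V^{1/2}=o_P(1)$.
\end{proof}

Thus, for a convergent learner, the interval is asymptotically no longer than the one in Theorem 4 of \citet{Tu2023}. It remains valid when their convergence assumption fails.

\section{Optimality of the adjustment}

The next theorem applies to all procedures, including those that know $\rho$ and the source code of the learner.

\begin{theorem}\label{thm:lower}
Fix positive stratum probabilities and a design satisfying Assumptions~\ref{a2} and~\ref{a3}. Let $V_0>0$, let $\rho:[0,1]\to(0,\infty)$ be nonincreasing, and let $0<v<V_0+\Lambda(\rho)$. There exist a sequence of learners and families $\mathcal P_n$ satisfying Assumption~\ref{a1} such that, along every sequence $P_n\in\mathcal P_n$, $V\to V_0$ and $\rho$ is a learning curve, and such that the following hold.
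\begin{enumerate}
\item[(i)] If intervals $I_n$ satisfy $\liminf_n\inf_{P\in\mathcal P_n}P(\tau\in I_n)\ge1-\alpha$, then their lengths satisfy
\[
\liminf_n\sup_{P\in\mathcal P_n}\sqrt n\,E|I_n|\ge2z\sqrt v .
\]
\item[(ii)] For all estimators $\tilde\tau$ and all $x>0$, $\liminf_n\sup_{P\in\mathcal P_n}P(\sqrt n|\tilde\tau-\tau|>x)\ge2\Phi(-x/\sqrt v)$.
\end{enumerate}
\end{theorem}

Together, Theorems~\ref{thm:main} and~\ref{thm:lower} show that the best expected length that can be guaranteed from the efficiency bound and the learning curve is asymptotically
\[
2z\,\{V+\Lambda(\rho)\}^{1/2}n^{-1/2}.
\]
A single procedure attains this length for all curves at once.

\begin{remark}
For a positive continuous curve, Proposition~\ref{prop:Lambda} shows that the full-sample oracle variance $V+\rho(1)$ can be guaranteed if and only if $\rho$ is constant on $[1/2,1]$. The gap can be arbitrarily large. For $\rho(t)=e^{-ct}$ with $c>0$, we have $\Lambda(\rho)=c/(e^c-1)>c\rho(1)$. On the other hand, $V+\rho(1/2)$ can always be guaranteed, whereas an even single split with the same excess risk has twice this variance.
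\end{remark}

\section{Discussion and Practical Recommendations}

Convergence of the learner is not needed for valid covariate adjustment under stratified randomization. The cost of using an arbitrary learner is determined exactly by its learning curve. By comparison, suppose that the excess risk after $tn$ units is $\rho(t)$. An equally weighted sequential estimator, such as that of \citet{Li2026}, then has a variance of at least $V+\int_0^1\rho$. For a positive curve, Proposition~\ref{prop:Lambda}(ii) shows that this exceeds $V+\Lambda(\rho)$ unless $\rho$ is constant on $(0,1)$. Their design-based theory covers adaptive designs, which ours does not. \citet{Zhang2026} also obtain validity without consistent learning, by changing the design to a two-stage one. \citet{Ma2026} allow the number of strata to grow, which we do not.

Our proofs use several known ideas. The coupling in Step 1 adapts the reordering argument of \citet{Bugni2018}. That averaging over subsamples gives stability was used by \citet{Chen2022} and proved for arbitrary algorithms by \citet{Soloff2024}. Stability of this order does not by itself give normality. The additional ingredient here is Lemma~\ref{lem:key}, which shows that a monotone fit cannot respond to any linear combination of many folds with small coefficients. It plays the role of the vanishing contractions in \citet{deJong1990}. The normal approximation uses Stein's method with difference operators, in the spirit of \citet{Chatterjee2008} and of the mixed normal limits of \citet{Nourdin2010}. The lower bound uses secret sharing \citep{Ito1989}.

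The results have limitations. They are asymptotic, the normal approximation is controlled only by powers of $1/M$, and we report no simulations. The sequence $r_n$ is not explicit, although any fixed $r$ gives exact asymptotic coverage. The optimality is minimax, and the least favorable learner is artificial, so a particular learner may permit a shorter interval. When convergence of the learner is credible, ordinary cross-fitting remains the simpler choice. Algorithm~\ref{alg} is meant for cases in which it is not.

\appendix

\section{Useful Lemmas}

Throughout this section $r$ is fixed, and constants $C$ do not depend on $n$, $M$ or the learner. For a function $F$ on subsets of $[M]$, define
\[
\Delta_jF(U)=F(U)-F(U\setminus j),\qquad \Delta_I=\prod_{j\in I}\Delta_j .
\]
These operators commute, and $\Delta_j\Delta_j=\Delta_j$. An omitted argument means $U=[M]$. The internal random numbers of the learner are drawn in advance, and every conditioning on folds includes them.

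\begin{lemma}\label{lem:couple}
Under Assumptions~\ref{a1}--\ref{a3}, with probability tending to one, the units picked in Step 1 of Algorithm~\ref{alg} coincide with an i.i.d.\ sample under simple randomization.
\end{lemma}

\begin{proof}
Append to each cell $(k,a)$ an infinite list of fresh draws from the law of $(X,Y(a))$ given $B=k$, and let Step 1 continue into these lists when necessary. Condition on all the $A_i$, $B_i$ and $A_i^*$. The indices picked are then fixed and distinct. By Assumptions~\ref{a1} and~\ref{a2}, the picked units are independent, and the $i$th has the law of $(X,Y(A_i^*))$ given $B=B_i$. Since the pairs $(B_i,A_i^*)$ are i.i.d., the extended procedure gives exactly the required sample. Put $\pi_1=\pi$ and $\pi_0=1-\pi$. Cell $(k,a)$ contains $n\{p_{[k]}\pi_a+o_P(1)\}$ units and is asked for at most $n\{(1-1/r)p_{[k]}\pi_a+o_P(1)\}$. So, with probability tending to one, no fresh draw is used.
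\end{proof}

\begin{lemma}\label{lem:bessel}
Let $f$ map subsets of $[M]$ into a Hilbert space, and let $u(U)=E_lf(S\cap U)$. Then
\[
\sum_{I\subseteq[M]}r^{-|I|}\|\Delta_Iu(U)\|^2\le E_l\|f(S\cap U)\|^2 .
\]
\end{lemma}

\begin{proof}
By Jensen's inequality, it suffices to treat a fixed inclusion probability $t\le1-1/r$. The variables $\chi_j=1-1\{j\notin S\}/(1-t)$ are independent, with mean zero and variance $t/(1-t)\le r$. Deleting $j$ from $U$ is the same as conditioning on $j\notin S$, so $\Delta_Iu(U)=E\{f(S\cap U)\prod_{j\in I}\chi_j\}$. Now apply Bessel's inequality.
\end{proof}

\begin{lemma}\label{lem:key}
Let $e_S$, $S\subseteq[M]$, be elements of a Hilbert space. Suppose that $R(S)=\|e_S\|^2\le C_0$ and
\begin{equation}\label{eq:pyth}
\|e_{S'}-e_S\|^2\le R(S')-R(S)\qquad\text{whenever }S'\subseteq S .
\end{equation}
Let $u(U)=E_le_{S\cap U}$ and $w=\sum_kc_k\Delta_ku$, where $c\in\mathbb R^M$. Then, for every $U$,
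\[
\|w(U)\|^2+\sum_j\|\Delta_jw(U)\|^2\le C\,|c|^{4/3}|c|_\infty^{2/3},
\]
where $C$ depends only on $r$ and $C_0$.
\end{lemma}

\begin{proof}
Fix $U$, and write $\tn F^2=\|F(U)\|^2+\sum_j\|\Delta_jF(U)\|^2$. Splitting $c$ into its positive and negative parts and rescaling, we may assume that $c\ge0$ and $|c|=1$. Put $s=|c|_\infty^{1/3}\le1$. Let $J$ be a random set that contains each $k$ independently with probability $sc_k\le s^4$. Define $f(S)=e_S-E_Je_{S\setminus J}$ and $F(U)=E_lf(S\cap U)$. Then, with $c_I=\prod_{k\in I}c_k$,
\begin{equation}\label{eq:expand}
F=\Big\{1-\prod_k(1-sc_k\Delta_k)\Big\}u=sw-\sum_{|I|\ge2}(-s)^{|I|}c_I\Delta_Iu .
\end{equation}

We first bound $F$. Let $\bar R(t)$ be the mean of $R$ over the subset of $U$ that contains each element independently with probability $t$, and put $\bar R(t)=\bar R(0)$ for $t<0$. By \eqref{eq:pyth}, $R$ is nonincreasing, and $\|f(S)\|^2\le E_JR(S\setminus J)-R(S)$. Given $t$, the set $(S\cap U)\setminus J$ contains each element of $U$ independently with probability at least $t-s^4$. Therefore
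\[
E_l\|f(S\cap U)\|^2\le r\int_{l/r}^{(l+1)/r}\{\bar R(t-s^4)-\bar R(t)\}\,dt\le rC_0s^4 .
\]
Lemma~\ref{lem:bessel} gives $\tn F^2\le r^2C_0s^4$.

By the Cauchy--Schwarz inequality, the last sum in \eqref{eq:expand} has squared seminorm at most
\[
\sum_{|I|\ge2}(2rs^2)^{|I|}c_I^2\ \cdot\ \sum_I(2r)^{-|I|}\tn{\Delta_Iu}^2 .
\]
The first factor is at most $\sum_{d\ge2}(2rs^2)^d/d!\le e^{2r}s^4$. The second equals
\[
\sum_I(2r)^{-|I|}(1+|I|+2r|I|)\,\|\Delta_Iu(U)\|^2,
\]
which is at most $C$ by Lemma~\ref{lem:bessel}. Hence $s\tn w\le Cs^2$, that is, $\tn w^2\le C|c|_\infty^{2/3}$.
\end{proof}

\begin{lemma}\label{lem:cov}
Let the folds be independent. Let $y_i(U)$ be a square-integrable function of the folds in $U$ that vanishes if $i\notin U$ and has mean zero given the folds other than $i$. Then $E(\sum_iy_i)^2\le\sum_{i,j}E(\Delta_jy_i)^2$.
\end{lemma}

\begin{proof}
Let $i\ne j$. The variable $y_i([M]\setminus j)$ does not involve fold $j$, so it is orthogonal to $y_j$. Likewise, $y_j([M]\setminus i)$ is orthogonal to $\Delta_jy_i$. Thus
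\[
E(y_iy_j)=E(\Delta_jy_i\,\Delta_iy_j)\le\{E(\Delta_jy_i)^2+E(\Delta_iy_j)^2\}/2 .
\]
Sum over $i\ne j$, and use $\Delta_iy_i=y_i$ for the diagonal terms.
\end{proof}

\section{Proof of Proposition~\ref{prop:Lambda}}

\begin{proof}
Admissible masses sum to at most one, so $\Lambda\ge\rho(1)$. A unit mass at $1/2$ is admissible because $2^d\ge d+1$. A sufficiently small mass at any $t<1$ is also admissible. This proves the first sentence.

(i) If $\varphi\ge1/\rho$ is a power series with nonnegative coefficients, then every admissible system satisfies $\sum_s\nu_s/\rho(t_s)\le\sum_s\nu_s\varphi(t_s)\le\int_0^1\varphi$. Hence $1/\Lambda\le\int_0^1\varphi$.

Conversely, fix an integer $j\ge2$, and restrict the points to the grid $\{0,j^{-2},\dots,1-j^{-2}\}$. The constraints with large $d$ then follow from the one with $d=0$, so maximizing $\sum_s\nu_s/\rho(t_s)$ is a finite linear program. Its dual gives a polynomial $\varphi_0$ with nonnegative coefficients such that $\varphi_0\ge1/\rho$ on the grid and $\int_0^1\varphi_0\le1/\Lambda$. Put
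\[
\varphi(t)=\varphi_0\{t+(1-t)/j\}+4t^j/\rho(1).
\]
This polynomial has nonnegative coefficients. If $t\le1-1/j$, there is a grid point between $t$ and $t+(1-t)/j$, so the first term is at least $1/\rho(t)$ by monotonicity. If $t>1-1/j$, then $4t^j\ge1$, so the second term is at least $1/\rho(t)$. Finally, $\int_0^1\varphi\le\{(1-1/j)\Lambda\}^{-1}+4/\{j\rho(1)\}$. Let $j\to\infty$.

(ii) Masses $1/j$ at $0,1/j,\dots,(j-1)/j$ are admissible, and the corresponding Riemann sums converge to $\int_0^11/\rho$. For the case of equality, take $\varphi=1/\rho$ in the first part of the proof of (i).

(iii) Suppose that $\rho(t_1)>\rho(1)$ with $t_1>1/2$. For small $\eta>0$, the polynomial $\varphi(t)=1/\rho(1)+\eta(t-t_1)$ has nonnegative coefficients, dominates $1/\rho$, and has integral less than $1/\rho(1)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Fix sequences of populations and learners. In Sections~\ref{sec:red}--\ref{sec:lim}, $r$ is fixed. We work with the i.i.d.\ sample of Lemma~\ref{lem:couple}. This does not affect limits in distribution, and it can only increase $E\hat\sigma$.

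\subsection{Reduction and moment bounds}\label{sec:red}

Let $h^\circ$, $\tau^\circ$ and $V^\circ$ be the versions of $h^*$, $\tau$ and $V$ for the clipped outcomes. Then $|h^\circ|\le L$. By uniform integrability, $E(Y-Y^\circ)^2$, $\|h^\circ-h^*\|$ and $V^\circ-V$ all tend to zero.

Let $g_S$ be the projection of $h^\circ$ onto the convex set $\mathcal C_S$. Put $e_S=h^\circ-g_S$ and $R(S)=\|e_S\|^2$. These depend only on the folds in $S$. Since $0\in\mathcal C_S$, we have $R(S)\le\|h^\circ\|^2\le C$. Since $g_{S'}\in\mathcal C_S$ for $S'\subseteq S$, the projection inequality gives \eqref{eq:pyth}. Thus Lemmas~\ref{lem:bessel} and~\ref{lem:key} apply for every realization of the data, with nonrandom constants.

By \eqref{eq:orth}, the population version of the criterion in Step 3 is $\|g-h^\circ\|^2$ plus a constant. So $\|\hat g_S-g_S\|^2$ is at most twice the largest deviation of the criterion from its population version over $\mathcal C_{[M]}$. This set is the convex hull of at most $2^{M+K}$ functions bounded by $3L$. The deviation is a quadratic form in the convex weights, so it is at most the largest deviation of the mean of $\omega^2(A)(Y^\circ-g)(Y^\circ-g')$ over pairs $g,g'$ of these functions. Hoeffding's inequality, conditionally on folds $1,\dots,M$, gives
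\begin{equation}\label{eq:stack}
E\max_S\|\hat g_S-g_S\|^2\le CL^2(M/q)^{1/2}\le CMn^{-1/4}.
\end{equation}

For $i\in[M]$, define the following sums over the units of fold $i$:
\[
\varepsilon_i=N^{-1/2}\sum\big[\omega(A)\{Y^\circ-h^\circ(X)\}-\tau^\circ\big],\qquad Z_i(f)=N^{-1/2}\sum\omega(A)f(X).
\]
Let $u_l(U)=E_le_{S\cap U}$ for $l\ge1$, and add an index $l=0$ with $u_0=0$. Put
\begin{gather*}
a_{il}(U)=1\{i\in U\}\big[\varepsilon_i+Z_i\{u_l(U\setminus i)\}\big],\qquad T_l=\sum_ia_{il},\\
G_{ijl}=\Delta_ja_{il},\qquad H_{ijkl}=\Delta_k\Delta_ja_{il},\qquad \Gamma_{ll'}=\sum_{i,j}G_{ijl}G_{jil'} .
\end{gather*}
Each of these is a function of $U$ that involves only the folds in $U$. Note that $\Delta_ia_{il}=a_{il}$.

Suppose that $f$ does not involve fold $i$. Given the other folds, $Z_i(f)$ has mean zero and variance $\|f\|^2/M$. If also $|f|\le16L$, then, because $L^2/q\le CM^{-2}$,
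\[
E\{Z_i(f)^4\mid\text{other folds}\}\le\frac{3\|f\|^4+CL^2\|f\|^2/q}{M^2}\le\frac{C(\|f\|^2+M^{-2})^2}{M^2}.
\]
In the same way, $E\varepsilon_i^4\le CM^{-2}$. Let $H_i=(H_{ijkl})_{j,k,l}$. Each entry of $H_i$ is either $a_{il}$ or $Z_i\{\Delta_Iu_l([M]\setminus i)\}$ with $i\notin I$ and $|I|\in\{1,2\}$, and each pair $(I,l)$ occurs at most three times. There are at most $M^2$ such sets $I$. The conditional Minkowski inequality and Lemma~\ref{lem:bessel} therefore give
\begin{equation}\label{eq:mom}
Ea_{il}(U)^4\le CM^{-2},\qquad E|H_i|^4\le CM^{-2},\qquad E|G|^2\le E|H|^2\le C .
\end{equation}
Applying Lemma~\ref{lem:cov} to $y_i=a_{il}$ and to $y_i=\Delta_ja_{il}$, we obtain
\begin{equation}\label{eq:energy}
ET_l^2\le C,\qquad \sum_jE(\Delta_jT_l)^2\le C .
\end{equation}

We now compare these quantities with the observed ones. For any $h$,
\[
N^{1/2}\{\bar\psi_i(h)-\tau\}/M=\varepsilon_i+\varepsilon_i'+Z_i(h^\circ-h),
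\]
where $\varepsilon'_i$ is $N^{-1/2}$ times the centered sum of $\omega(A)(Y-Y^\circ)$ over fold $i$. Thus, for $l\ge1$, $N^{1/2}(\hat\tau_l-\tau)$ and $N^{1/2}d_{ijl}/M$ differ from $T_l$ and $G_{ijl}$ in only three ways.
\begin{itemize}
\item The terms $\varepsilon_i'$ enter the sum and the diagonal of the array. They are independent and centered, and their total variance is $o(1)$.
\item The functions $\hat g_S$ replace $g_S$. By \eqref{eq:stack}, this changes each of at most $M^2$ terms by a variable with second moment $O(n^{-1/4})$.
\item The diagonal is centered at $\hat\tau_l$ instead of $\tau$. This is a change of squared norm $N(\hat\tau_l-\tau)^2/M$.
\end{itemize}
Since $M\le\log_2n$ and $\hat\Gamma_{ll'}=(N/M^2)\sum_{i,j}d_{ijl}d_{jil'}$, it follows that
\begin{equation}\label{eq:equiv}
E\{N^{1/2}(\hat\tau_l-\tau)-T_l\}^2\to0,\qquad E|\hat\Gamma_{ll'}-\Gamma_{ll'}|\to0\qquad(l,l'\ge1).
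\end{equation}

\subsection{A Stein identity}

Fix $\lambda\in\mathbb R^{r-1}$, and write $a_i=\sum_l\lambda_la_{il}$, $G^\lambda_{ij}=\sum_l\lambda_lG_{ijl}$ and $T^\lambda=\sum_ia_i$. For a smooth compactly supported function $f$, let
\[
\Psi=\exp(\ii T^\lambda)\,f(\Gamma,|G|^2).
\]
We claim that
\begin{equation}\label{eq:stein}
E\{(T^\lambda-\ii\lambda^\T\Gamma\lambda)\Psi\}\to0 .
\end{equation}

The entries of $\Gamma$ are quadratic forms in $G$ of norm at most one, and $|G|$ is bounded on the support of $f$. So $\Psi$ and its first two derivatives in $(T^\lambda,G)$ are bounded independently of $M$. Let $\zeta_j^2=(\Delta_jT^\lambda)^2+|\Delta_jG|^2$. Then $|\Delta_j\Psi|\le C\zeta_j$, and $\sum_jE\zeta_j^2\le C$ by \eqref{eq:mom} and \eqref{eq:energy}.

Because $\Psi([M]\setminus j)$ does not involve fold $j$, it is orthogonal to $a_j$. Taylor's formula then gives
\begin{equation}\label{eq:ibp}
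E(T^\lambda\Psi)=\sum_jE(a_j\Delta_j\Psi)=\ii E\Big(\Psi\sum_ja_j\Delta_jT^\lambda\Big)+E\Big\langle\nabla_G\Psi,\sum_ka_k\Delta_kG\Big\rangle+o(1).
\end{equation}
Indeed, for any $\eta>0$, the remainder is at most
\[
C\sum_jE\{|a_j|\min(\zeta_j,\zeta_j^2)\}\le C\eta\sum_jE\zeta_j^2+\frac C\eta\sum_jE(a_j^2\zeta_j)\le C\eta+\frac C{\eta\sqrt M}.
\]

For each $i$, let $c^{(i)}_k=a_k([M]\setminus i)$. The vector $c^{(i)}$ does not involve fold $i$, and
\[
c_i^{(i)}=0,\qquad a_k=c_k^{(i)}+G^\lambda_{ki}.
\]
By \eqref{eq:mom}, $E|c^{(i)}|^2\le C$ and $E|c^{(i)}|_\infty^2\le CM^{-1/2}$. Put $W_{ijl}=\sum_kc_k^{(i)}H_{ijkl}$ and $w=\sum_kc_k^{(i)}\Delta_ku_l$, treating the coefficients as constants when differencing $w$. Then $W_{iil}=Z_i\{w([M]\setminus i)\}$, and $W_{ijl}=Z_i\{\Delta_jw([M]\setminus i)\}$ for $j\ne i$. Lemma~\ref{lem:key} and H\"older's inequality yield
\begin{equation}\label{eq:W}
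E|W|^2\le\frac CM\sum_iE\big(|c^{(i)}|^{4/3}|c^{(i)}|_\infty^{2/3}\big)\le CM^{-1/6}.
\end{equation}

Consider the second term on the right of \eqref{eq:ibp}. The $(i,j,l)$ entry of $\sum_ka_k\Delta_kG$ is $W_{ijl}+\sum_kG^\lambda_{ki}H_{ijkl}$. So this array has norm at most $|W|+|G^\lambda|\max_i|H_i|$. By \eqref{eq:mom}, $E\max_i|H_i|^4\le C/M$. Together with \eqref{eq:W}, this shows that the second term tends to zero.

For the first term, write
\[
\sum_ja_j\Delta_jT^\lambda=\sum_{i,j}(G^\lambda_{ji}+c_j^{(i)})G^\lambda_{ij}=\lambda^\T\Gamma\lambda+\sum_iy_i,\qquad y_i=\sum_l\lambda_lW_{iil}.
\]
Each $y_i$ has mean zero given the folds other than $i$. Hence
\[
\Big|E\Big(\Psi\sum_iy_i\Big)\Big|=\Big|\sum_iE(y_i\Delta_i\Psi)\Big|\le C(E|W|^2)^{1/2}\to0 .
\]
This proves \eqref{eq:stein}.

\subsection{Asymptotic distribution}\label{sec:lim}

Every subsequence has a further subsequence along which $V\to V_\infty>0$ and $(T,\Gamma,|G|^2)$ converges in distribution to some $(T_\infty,\Gamma_\infty,Q)$. Since $T$ is bounded in $L_2$, \eqref{eq:stein} holds with equality in the limit, for all $\lambda$ and $f$. Apply it with $\xi\lambda$ in place of $\lambda$ and with $f\exp(\xi^2\lambda^\T\Gamma\lambda/2)$ in place of $f$. This shows that
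\[
\xi\mapsto E\big\{\exp(\ii\xi\lambda^\T T_\infty+\xi^2\lambda^\T\Gamma_\infty\lambda/2)\,f(\Gamma_\infty,Q)\big\}
\]
has derivative zero for $\xi>0$. Comparing $\xi=0$ with $\xi=1$ gives $E\{\exp(\ii\lambda^\T T_\infty)\mid\Gamma_\infty\}=\exp(-\lambda^\T\Gamma_\infty\lambda/2)$. Thus $\Gamma_\infty$ is almost surely positive semidefinite, and
\begin{equation}\label{eq:mixed}
T_\infty\mid\Gamma_\infty\sim\mathcal N(0,\Gamma_\infty).
\end{equation}

Next, $\Gamma_{0l}=\sum_i\varepsilon_ia_{il}$. By \eqref{eq:orth} for the clipped outcomes, Lemma~\ref{lem:cov} applies to $y_i(U)=\varepsilon_ia_{il}(U)-1\{i\in U\}V^\circ/M$. With \eqref{eq:mom}, it gives
\[
E(\Gamma_{0l}-V^\circ)^2\le\sum_iE(\varepsilon_i^2|H_i|^2)\le C/M .
\]
So $\Gamma_{\infty,0l}=V_\infty$ for all $l\ge0$. The Cauchy--Schwarz inequality for $\Gamma_\infty$ now shows that $b^\T\Gamma_\infty b\ge V_\infty$ for every probability vector $b$ on $\{1,\dots,r-2\}$.

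The vector $\hat b$ is a continuous function of $\hat\Gamma$, because it minimizes a strictly convex objective. By \eqref{eq:equiv}, \eqref{eq:mixed} and the continuous mapping theorem, we conclude that, along the whole sequence,
\begin{equation}\label{eq:A}
\sqrt n(\hat\tau-\tau)/\hat\sigma\stackrel d\to\mathcal N(0,1),\qquad P(\hat\sigma^2<V-1/r)\to0 .
\end{equation}

Let $b_n$ be a probability vector on $\{1,\dots,r-2\}$ that minimizes $E(b^\T T)^2$, and let $\mathcal V_n$ be the minimum. Pass to a further subsequence along which $b_n\to b$. By construction, $\hat b^\T\hat\Gamma_+\hat b\le b^\T\hat\Gamma_+b+1/r$. The square root of the right side is bounded in $L_2$, so its mean converges. By \eqref{eq:mixed} and Fatou's lemma, $E(b^\T\Gamma_\infty b)=E(b^\T T_\infty)^2\le\liminf\mathcal V_n$. Jensen's inequality therefore gives
\begin{equation}\label{eq:B}
\limsup_n\big\{(N/n)^{1/2}E\hat\sigma-(\mathcal V_n+1/r)^{1/2}\big\}\le0 .
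\end{equation}

The sequences of populations and learners were arbitrary. So, for each fixed $r$, \eqref{eq:A} and \eqref{eq:B} hold uniformly over $\mathcal P_n$ and over all learners, where the convergence in distribution is measured in Kolmogorov distance. By a diagonal argument, they continue to hold for some sequence $r=r_n\to\infty$ that does not depend on the learner. For this sequence, $N/n\to1$. This proves part (i) and the first claim of part (ii). It remains to bound $\mathcal V_n$.

\subsection{The variance bound}

Let $r=r_n$. We show that $\limsup\mathcal V_n\le\limsup V+\Lambda(\rho)$. Fix an admissible system $(t_s,\nu_s)$ and $\eta>0$. Choose $\delta>0$ such that $\max_st_s+2\delta<1$ and
\begin{equation}\label{eq:adm}
\sum_s\nu_s(t_s+2\delta)^d\le\frac{1+\eta}{d+1}\qquad\text{for all }d\ge0 .
\end{equation}
This is possible because the left side decays geometrically in $d$, uniformly for small $\delta$, so only finitely many $d$ need to be checked. For large $n$, choose $l(s)$ with $[l(s)/r,(l(s)+1)/r]\subseteq[t_s+\delta,t_s+2\delta]$.

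The stratum means of $h^\circ-\hat h_S$ and of $h^\circ$ lie in $[-2L,2L]$, and $\|h^\circ-h^*\|\to0$. Hence $R(S)\le\min\{D(\hat h_S),D(0)\}+o(1)$, uniformly. Under $E_{l(s)}$, the training size $q|S\setminus i|$ exceeds $(t_s+\delta/2)n$ with probability tending to one. By Definition~\ref{def:curve}, for large $n$ and all $i$ and $s$,
\begin{equation}\label{eq:risk}
E\,E_{l(s)}R(S\setminus i)\le\rho_s:=\rho(t_s)+\eta .
\end{equation}

Put $\mathcal I=\sum_s\nu_s/\rho_s$, and let $b$ give weight $\nu_s/(\rho_s\mathcal I)$ to $l(s)$, adding the weights when indices coincide. Then
\[
b^\T T=\sum_i\varepsilon_i+\sum_iZ_i(\bar u_i),\qquad \bar u_i=\sum_s\frac{\nu_s}{\rho_s\mathcal I}E_{l(s)}e_{S\setminus i}.
\]
The first sum has variance $V^\circ$, and it is orthogonal to the second by \eqref{eq:orth}.

Write $e_S=\sum_Je_{S,J}$ for the Hoeffding decomposition with respect to the folds \citep{Efron1981}. Here $e_{S,J}$ involves only the folds in $J$, has mean zero when any one of them is integrated out, and vanishes unless $J\subseteq S$. Components with different $J$ are orthogonal. Decompose $\bar u_i=\sum_{J\not\ni i}\bar u_{i,J}$ in the same way. The variable $Z_i(\bar u_{i,J})$ is a Hoeffding component with index $J\cup\{i\}$, and exactly $|J|+1$ pairs $(i,J)$ share this index. Therefore
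\begin{equation}\label{eq:hoeff}
E\Big\{\sum_iZ_i(\bar u_i)\Big\}^2\le\frac1M\sum_i\sum_{J\not\ni i}(|J|+1)E\|\bar u_{i,J}\|^2 .
\end{equation}
Since $e_{S\setminus i,J}$ vanishes unless $J\subseteq S$, the Cauchy--Schwarz inequality gives
\[
\|\bar u_{i,J}\|^2\le\Big\{\sum_s\nu_sE_{l(s)}1\{J\subseteq S\}\Big\}\Big\{\sum_s\frac{\nu_s}{\rho_s^2\mathcal I^2}E_{l(s)}\|e_{S\setminus i,J}\|^2\Big\}.
\]
By \eqref{eq:adm}, the first factor is at most $(1+\eta)/(|J|+1)$. Summing over $J$ and using \eqref{eq:risk}, we find that \eqref{eq:hoeff} is at most $(1+\eta)/\mathcal I$. Thus $\mathcal V_n\le V^\circ+(1+\eta)/\mathcal I$ for large $n$. Let $\eta\to0$, and take the infimum over admissible systems. With \eqref{eq:B}, this completes the proof.\qed

\section{Proof of Theorem~\ref{thm:lower}}

We construct a prior on populations under which the learner has the required curve but the posterior variance of the treatment effect is at least $v/n$. By Proposition~\ref{prop:Lambda}(i), there is a polynomial $\varphi(t)=\sum_{d=0}^{\bar d}\alpha_dt^d$, with all $\alpha_d>0$, such that
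\[
\varphi\ge1/\rho\ \text{ on }[0,1],\qquad V_0+\Big(\int_0^1\varphi\Big)^{-1}>v .
\]
Put $\beta_d=\alpha_d\,d!/n^d$, $s=\{\pi(1-\pi)\}^{1/2}$ and $\xi(a)=(a-\pi)/s$.

\subsection{The populations and the learner}

The covariate consists of $B$ and an independent label $x$, uniform on $[n_*]$, where $n_*\ge n^3$ is chosen below. Under the prior, draw independently
\[
\theta\sim\mathcal N(0,n^{-1/2}),\qquad \gamma_J\sim\mathcal N(0,1/\beta_{|J|-1})\quad\text{for }J\subseteq[n_*],\ 1\le|J|\le\bar d+1 .
\]
A unit with label $x$ and independent noise $\epsilon\sim\mathcal N(0,1)$ has the latent outcomes
\[
Y^\dagger(a)=s\{\theta\xi(a)+\gamma_{\{x\}}+V_0^{1/2}\epsilon\}.
\]
For these outcomes, the treatment effect is $\theta$, the efficiency bound is $V_0$, and the optimal adjustment is $s\gamma_{\{x\}}+(1-2\pi)\theta$.

A \emph{configuration} is a nonempty set $S$ of at most $n$ pairs $(x,a)$ with distinct labels. For $J\subseteq S$, put $\xi_J=\prod_{(x,a)\in J}\xi(a)$, and identify $J$ with its set of labels when it indexes $\gamma$. For each label $y$ that does not occur in $S$, define
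\[
\Theta_S=\sum_J\beta_{|J|}\xi_J^2,\qquad \eta_S(y)=\frac1{\Theta_S}\sum_J\beta_{|J|}\,\xi_J\,\gamma_{J\cup\{y\}},\qquad \mu_S(y)=\gamma_{\{y\}}-\eta_S(y),
\]
where the sums run over $J\subseteq S$ with $0\le|J|\le\bar d$. Under the prior, $\eta_S(y)$ has mean zero and variance $1/\Theta_S$.

We now arrange that the vector $\mu_S$ can be read from the data when all pairs in $S$ are observed, and that nothing is revealed about it in this way otherwise. Encode $\mu_S$ injectively and measurably as a point of a finite-dimensional torus. As part of the prior, split this point into $|S|$ shares, one for each pair in $S$, that are uniformly distributed subject to summing to it. Do this independently for each $S$. Any proper subset of the shares of $S$ is then uniform and independent of $\mu_S$. Each pair $(x,a)$ holds finitely many shares, which we encode injectively and measurably as one number $w(x,a)\in[0,1)$. The potential outcomes are
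\[
Y(a)=n^{-1}\{\lfloor nY^\dagger(a)\rfloor+w(x,a)\}.
\]
Thus $|Y(a)-Y^\dagger(a)|\le1/n$, and $w(x,A)$ is the fractional part of $nY$. In particular, $|\tau-\theta|\le2/n$ and $V=V_0+O(1/n)$.

If the training sample forms a configuration $S$, the learner reads the shares, recovers $\mu_S$, and predicts $s\mu_S(y)$ at every label $y$ not in $S$. In all other cases it predicts zero. This algorithm does not depend on the parameters drawn from the prior.

\subsection{The learning curve}

Fix $n$ and $m\le n$. Given the parameters, consider the mean of $\{\text{prediction}/s-\gamma_{\{y\}}\}^2$ over a training sample of size $m$ and a test label $y$. It is an average over $(m+1)$-tuples of labels. Under the prior, the terms have variances bounded independently of $n_*$, and terms with disjoint labels are independent. Tuples with a repeated label form a fraction $O(n^2/n_*)$. By Chebyshev's inequality, this mean converges in prior probability, as $n_*\to\infty$, to $E(1/\Theta_S)$, where $S$ has $m$ independent Bernoulli$(\pi)$ assignments. Similarly, the average of $\gamma_{\{x\}}^4$ over labels converges to $3/\alpha_0^2$.

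Choose $n_*$ so large that, with prior probability at least $1-1/n$, all these $n+1$ quantities are within $1/n$ of their limits. Let $\mathcal G_n$ be the intersection of this event with $\{|\theta|\le n^{-1/8}\}$. Its prior probability tends to one. Let $\mathcal P_n$ be the family of populations arising from $\mathcal G_n$. The outcomes have uniformly bounded fourth moments, so Assumption~\ref{a1} holds for $n$ large enough.

Since $\xi$ is bounded,
\[
\Theta_S=\varphi\Big\{n^{-1}\sum_{(x,a)\in S}\xi(a)^2\Big\}+O(1/n).
\]
Also $\Theta_S\ge\alpha_0$ and $E\xi(A)^2=1$. Hence $E(1/\Theta_S)=1/\varphi(m/n)+o(1)\le\rho(m/n)+o(1)$, uniformly in $m\le n$. On $\mathcal G_n$, $h^*$ differs from $s\gamma_{\{x\}}$ by $o(1)$, uniformly. By the observation after Definition~\ref{def:curve}, $\rho$ is a learning curve along every sequence in $\mathcal P_n$.

\subsection{The posterior variance}

With probability tending to one, the $n$ units of the trial have distinct labels and form a configuration $S_0$. Condition on the labels, strata and assignments, which are independent of $(\theta,\gamma,\epsilon_1,\dots,\epsilon_n)$. Give the statistician the latent outcomes $Y_i^\dagger(A_i)$ and the vectors $\mu_S$ for all $S\subseteq S_0$. The actual data can be simulated from this information, because for every other configuration only a proper subset of its shares is observed.

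The revealed quantities are linear functions of the Gaussian vector $(\theta,\gamma,\epsilon)$. For any $\kappa\in[0,1]$, they are unchanged by the shift
\[
\theta\mapsto\theta+1,\qquad \gamma_J\mapsto\gamma_J-\kappa\xi_J\ \ (J\subseteq S_0),\qquad \epsilon_i\mapsto\epsilon_i-(1-\kappa)V_0^{-1/2}\xi(A_i).
\]
For the latent outcomes this is immediate. Now let $S\subseteq S_0$. If $y$ is not a label of $S_0$, then neither $\gamma_{\{y\}}$ nor $\eta_S(y)$ changes. If $(y,a)\in S_0\setminus S$, then both change by $-\kappa\xi(a)$, by the definition of $\Theta_S$. In both cases $\mu_S(y)$ is unchanged.

By Assumption~\ref{a3}, $n^{-1}\sum_i\xi(A_i)^2\to1$ in probability. So the squared length of the shift, in the inner product given by the prior precision, is
\[
n^{1/2}+\kappa^2\sum_{d=0}^{\bar d}\beta_d\sum_{\substack{J\subseteq S_0\\|J|=d+1}}\xi_J^2+\frac{(1-\kappa)^2}{V_0}\sum_i\xi(A_i)^2=n\Big\{\kappa^2\int_0^1\varphi+\frac{(1-\kappa)^2}{V_0}+o_P(1)\Big\}.
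\]
For the best $\kappa$, the expression in braces tends to $\{V_0+(\int_0^1\varphi)^{-1}\}^{-1}<1/v$. The component of the Gaussian vector along the shift is independent of the revealed quantities. Its contribution to the variance of $\theta$ is the reciprocal of the squared length. Hence, with probability tending to one, the posterior of $\theta$ is normal with variance at least $v/n$.

Let $F(x)=2\Phi(x)-1$, which is increasing, concave and Lipschitz on $[0,\infty)$. Since $|\tau-\theta|\le2/n$, every data-dependent interval $I_n$ satisfies
\[
P(\tau\in I_n)\le E\,F\Big(\frac{\sqrt n\,|I_n|}{2\sqrt v}\Big)+o(1),
\]
where both sides are averaged over the prior. Both are expectations of bounded variables, so the inequality persists when the prior is conditioned on $\mathcal G_n$. Jensen's inequality then gives
\[
\inf_{P\in\mathcal P_n}P(\tau\in I_n)\le F\Big(\sup_{P\in\mathcal P_n}\frac{\sqrt n\,E|I_n|}{2\sqrt v}\Big)+o(1).
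\]
This proves (i). Taking $I_n=[\tilde\tau-x/\sqrt n,\ \tilde\tau+x/\sqrt n]$ proves (ii).\qed

\end{document}
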